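\documentclass{article}
\usepackage{geometry,amsthm,amssymb,amsmath,hyperref}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\length}{length}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\theoremstyle{definition}
\newtheorem*{defx*}{Definition}
\newtheorem{definition}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{colx}{Corollary}
\newtheorem{question}{Question}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\title{Homological Stability of Torus Fibrations Over $S^2$\\Under Fibre Sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study moduli spaces of torus fibrations over the $2$-sphere with arbitrary singularities, trivialised near one regular fibre.
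We show that fibre sum with the rational elliptic surface preserves their integral homology, in a range of degrees that grows linearly with the number of nodal fibres.
For Lefschetz fibrations the stable homology is that of $\Omega^2(S^3\vee S^3\vee S^4)$.
This computes the homology of the groups of liftable braids in the same range.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{torus fibration} $f:M^4\to S^2$ is a map that is a bundle of oriented tori away from a finite branch set.
Once $f$ is trivialised near a regular fibre, a system of loops around the $n$ branch points gives a \emph{global monodromy} $t=(g_1,\ldots,g_n)$ in $\SL(2,\Z)$ with $g_1\cdots g_n=I$.
We allow an arbitrary product $w=g_1\cdots g_n$, so as to include fibrations over the disc.
The braid group $B_n$ acts on tuples by the elementary transformations
\[
(\ldots,g_i,g_{i+1},\ldots)\longmapsto(\ldots,g_{i+1},g_{i+1}^{-1}g_ig_{i+1},\ldots),
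\]
and its orbits are the \emph{Hurwitz classes}.
The \emph{type} of $t$ is the multi-set of conjugacy classes of its components.
We write $\Gamma(t)\subset B_n$ for the stabiliser of $t$.

Set $L=\left[\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right]$ and $R=\left[\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right]$.
The conjugates of $L$ are called \emph{nodal}; they are the fibre monodromies of Lefschetz fibrations.
For a Lefschetz fibration, $\Gamma(t)$ is the group of \emph{liftable braids}, those covered by a fibre-preserving diffeomorphism that is the identity over the boundary of the disc (see \cite{Moi77,Jac26}).

\begin{defx*}
Let $\cO$ be a finite multi-set of non-nodal conjugacy classes and let $w\in\SL(2,\Z)$.
Consider the tuples with product $w$ whose type consists of $\cO$ and $m$ nodal classes.
The \emph{moduli space} $\cH_m(\cO,w)$ is the homotopy quotient of this set by $B_n$, where $n=|\cO|+m$.
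\end{defx*}

Thus $\cH_m(\cO,w)$ is a covering of the configuration space of $n$ points in the disc, and a point of it is a branch set together with a monodromy homomorphism.
It has one component $K(\Gamma(t),1)$ for each Hurwitz class.
The $12$-tuple $U=(L,R^{-1})^6$ is a global monodromy of the rational elliptic surface.
Fibre sum with this surface is the concatenation $t\mapsto t\bullet U$, and it defines the \emph{stabilisation}
\[
\cH_m(\cO,w)\longrightarrow\cH_{m+12}(\cO,w).
\]

The known classification theorems describe the components of these spaces.
Moishezon and Livn\'e \cite[Part II]{Moi77} proved that a tuple of nodal elements with product $I$ is Hurwitz equivalent to a power of $U$.
Zhang \cite[Theorem A]{Zha23} proved that two tuples of the same type with product $I$ become Hurwitz equivalent after enough stabilisations.
For Lefschetz fibrations of higher genus there are the stable classifications of \cite{Aur05,EHKT15}.
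To pass from single fibrations to families one needs the rest of the topology, and two questions arise.

\begin{question}
Does the homology of $\cH_m(\cO,w)$ become independent of $m$ under stabilisation?
\end{question}

\begin{question}
What is the homology of the groups of liftable braids?
\end{question}

L\"onne \cite{Lon04a,Lon04b} related these groups to the monodromy of algebraic families, and found generators for the alternating tuples $(L,R^{-1},L,\ldots)$ of length at most $6$.
Jackson \cite{Jac25,Jac26} showed that they have infinite index in the braid group, apart from a short list of cases.
When $\SL(2,\Z)$ is replaced by a finite group, homological stability is due to Ellenberg, Venkatesh and Westerland \cite{EVW16} and to Landesman and Levy \cite{LL25}.
Their arguments depend on the finiteness of the conjugacy classes.
We know of no earlier stability theorem in positive degree for $\cH_m(\cO,w)$.

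\subsection*{Homology with stabilisation}

Let $T$ be the Bass--Serre tree of $\PSL(2,\Z)=\Z/3*\Z/2$, with edges of length $1$.
Write $|g|$ for the translation length of $g$ on $T$; for instance $|L|=2$.
The \emph{size} of $(\cO,w)$ is
\[
s=(1+|w|)^2+\sum_{Cl(g)\in\cO}(1+|g|)^2 .
\]
Our first result answers Question 1 for every type of singularities.

\begin{thmx}\label{thm:A}
There is an absolute constant $C$ such that, for all $\cO$ and $w$, the stabilisation induces an isomorphism
\[
H_i(\cH_m(\cO,w);\Z)\longrightarrow H_i(\cH_{m+12}(\cO,w);\Z)
\]
whenever $m\ge C(i+s)$.
\end{thmx}

The range has to depend on the singularities, even for $i=0$.
Degtyarev \cite{Deg11} found exponentially many Hurwitz classes with $k+2$ nodal components and the same product $w$, where $|w|$ is linear in $k$.
We have made no attempt to optimise $C$.

\begin{colx}\label{cor:1}
Let $t$ be any tuple in $\SL(2,\Z)$, with non-nodal classes $\cO$ and product $w$.
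\begin{enumerate}[(i),topsep=0pt,itemsep=0pt]
\item The map $H_i(\Gamma(t\bullet U^k);\Z)\to H_i(\Gamma(t\bullet U^{k+1});\Z)$ is an isomorphism for $12k\ge C(i+s)$.
\item If $w=I$ and $t$ has $m\ge Cs$ nodal components, then $\cH_m(\cO,I)$ is a $K(\Gamma(t),1)$.
\end{enumerate}
\end{colx}

\subsection*{The stable homology}

For Lefschetz fibrations we identify the limit, which answers Question 2 in the stable range.

\begin{thmx}\label{thm:B}
Let $t$ be a tuple of $m$ nodal elements with product $w$.
If $m\ge C\big(i+(1+|w|)^2\big)$, then
\[
H_i(\Gamma(t);\Z)\cong H_i\big(\Omega^2(S^3\vee S^3\vee S^4);\Z\big).
\]
\end{thmx}

For the full braid group the stable homology is that of $\Omega^2S^3$ \cite{Seg73}, and it vanishes rationally above degree $1$.
The liftable braids have much more.

\begin{colx}\label{cor:2}
Let $t_m$ be the alternating tuple of length $m$, so that $t_{12k}=U^k$ belongs to the elliptic surface $E(k)$.
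For large $m$ the abelianisation of $\Gamma(t_m)$ is $\Z^2$.
The $i$-th Betti number of $\Gamma(t_m)$ is independent of $m$ for $m\ge C(i+9)$.
These stable Betti numbers are $1,2,2,3,6,11,\ldots$, and they grow exponentially.
\end{colx}

\subsection*{The complex of summands}

The main step is to understand all the ways of splitting off a rational elliptic surface.
A \emph{summand} is a disc in the base that contains exactly $12$ branch points, all nodal, and has trivial monodromy along its boundary.
Isotopy classes of disjoint summands span a simplicial complex $K$, defined in Subsection \ref{ss:marked}.

\begin{thmx}\label{thm:C}
There is an absolute constant $C_1$ such that $K$ is $q$-connected whenever $m\ge C_1(q+s)$.
\end{thmx}

The usual surgery arguments do not apply to $K$, because surgery changes the monodromy along a curve.
We use conformal geometry instead.
The tree $T$ is one-dimensional, so the base carries metrics of area at most $m$ in which short curves have short monodromy, and such metrics can be chosen in families.
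In a conformal coordinate, the annuli of Korevaar \cite{Kor93} and Grigor'yan--Netrusov--Yau \cite{GNY04} give linearly many disjoint regions, each with many nodal points and a short boundary.
Every such region contains a summand.
Families of surfaces of small area were used for a different stabilisation problem by Hass, Thompson and Thurston \cite{HTT09}.

The passage from Theorem \ref{thm:C} to Theorem \ref{thm:A} follows the scheme of \cite{HW10,RWW17,Kra19}.
Theorem \ref{thm:B} then comes from the group completion theorem and a computation with the trefoil knot.
The method uses the action on a tree, and we make no claim about fibres of higher genus.

\section{Fibre sums and summands}

\subsection{Marked spheres}\label{ss:marked}

\begin{definition}
A \emph{marked sphere} is an oriented $2$-sphere $S$ with a finite subset $P$ and a homomorphism $\rho:\pi_1(S\setminus P)\to\SL(2,\Z)$.
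Each $p\in P$ is declared either \emph{nodal} or \emph{special}.
The local monodromy $g_p$ is conjugate to $L$ at a nodal point and is arbitrary at a special point.
We require at least one special point, and we call one of them $\infty$.
We write $m$ for the number of nodal points and set
\[
s=\sum_{p\text{ special}}(1+|g_p|)^2 .
\]
\end{definition}

A tuple defines a marked sphere by collapsing the boundary of the disc to $\infty$, and the two meanings of $m$ and $s$ agree.
Note that $s\ge1$ and that there are at most $s$ special points.

\begin{definition}
A \emph{summand} is a closed disc $d\subset S$, with boundary in $S\setminus P$, that contains $12$ nodal points and no special point and satisfies $\rho(\partial d)=I$.
The vertices of $K$ are the summands up to isotopy fixing $P$.
A set of vertices spans a simplex if it has pairwise disjoint representatives.
\end{definition}

Geodesic representatives of the boundaries realise all disjointness relations at once, so $K$ is a flag complex.
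The link of a simplex with $a$ vertices is the complex of the marked sphere obtained by collapsing its summands to special points.
This replaces $(m,s)$ with $(m-12a,s+a)$.
We prove Theorem \ref{thm:C} for all marked spheres.

\subsection{Existence of a summand}

The curves in the next proof are a form of the charts used in \cite{EHKT15}.

\begin{lemma}\label{lem:exist}
Let $\ell$ be the sum of $|g_p|$ over the special points of a marked sphere.
If $m\ge3\ell+12$, then there is a summand.
\end{lemma}

\begin{proof}
Remove a small open disc around each marked point, and call the resulting surface $\Sigma$.
Consider $\rho$-equivariant maps $u:\widetilde\Sigma\to T$ that are transverse to the midpoints of the edges.
We require $u$ to send each boundary line homeomorphically onto the axis of its monodromy, or to a fixed vertex if the monodromy has finite order.
Such maps exist because $T$ is contractible.

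The preimage of the midpoints descends to a $1$-manifold in $\Sigma$.
It has two ends at each nodal point, and $\ell$ ends in total at the special points.
Join the two ends at each nodal point through that point.
We obtain $\ell/2$ arcs and some circles, all disjoint, which we call \emph{strings}.
Choose $u$ with the least number of circles.

\textbf{Step 1.} \emph{Six consecutive nodal points on a string are enclosed by a curve with monodromy $\pm I$.}

Walk along one side of a lifted string, passing every nodal point on that side.
The image under $u$ stays near one vertex $v$ of $T$.
Each piece of the string between two marked points lies over an edge at $v$.
Passing a nodal point changes this edge by the turn that the axis of its monodromy makes at $v$.
The nodal monodromies are all conjugate, and we pass them all with the same orientation.
Hence this turn is always the same generator of the stabiliser of $v$, which has order $2$ or $3$.

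After six nodal points we are therefore back over the initial edge, on either side of the string.
So the monodromy around the six points fixes an edge of $T$, and it equals $\pm I$.

\textbf{Step 2.} \emph{If a circle $\gamma$ contains a nodal point, then it is the only string.}

Otherwise there is an embedded arc $\beta\subset\Sigma$ from another string to $\gamma$ whose interior misses all strings.
The two ends of a lift of $\beta$ lie over edges at a common vertex.
Prolong $\beta$ alongside $\gamma$ past at most two nodal points, spiralling if necessary.
By the description in Step 1, we can arrange in this way that both ends lie over the same edge.
Now homotope $u$ near $\beta$, pushing the image of $\beta$ across the midpoint of that edge.
This joins the two strings by a band along $\beta$ and lowers the number of circles, a contradiction.

\textbf{Step 3.}
By Step 2, the nodal points lie on a single circle or on the $\ell/2$ arcs.
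As $m\ge6$ and $m>5\ell/2$, some string contains six of them.
Step 1 gives a disc with six nodal points and boundary monodromy $\pm I$.
The sign is $-$, because $L$ generates the abelianisation $\Z/12$ of $\SL(2,\Z)$.

Collapse this disc to a special point.
This leaves $\ell$ unchanged and lowers $m$ by $6$, so the same argument gives a second such disc, disjoint from the first.
The two discs joined by a band form a summand.
\end{proof}

\subsection{Connectivity criteria}

We collect four general facts about simplicial complexes.
The first is the homotopical form of a result of Meshulam \cite{Mes01}.

\begin{lemma}\label{lem:flag}
Let $X$ be a non-empty flag complex in which every set of at most $2q+2$ vertices has a common neighbour.
Then $X$ is $q$-connected.
\end{lemma}

\begin{proof}
Use induction on $q\ge-1$, and cover $X$ by the closed stars of its vertices.
Stars are contractible.
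For $2\le j\le q+2$, an intersection of $j$ stars is a flag complex that satisfies the hypothesis for $q-j+1$, since $2(q-j+1)+2+j\le2q+2$.
So it is $(q-j+1)$-connected.
The nerve contains every simplex with at most $2q+2$ vertices, hence is $q$-connected.
The nerve theorem \cite{Bjo03} concludes the proof.
\end{proof}

\begin{lemma}\label{lem:select}
Let $B$ be a contractible compact polyhedron and $Y$ a simplicial complex.
Suppose given an open set $O_v\subset B$ for each vertex $v$ of $Y$, such that for every $y\in B$ the full subcomplex on $\{v\mid y\in O_v\}$ is $q$-connected.
Let $X\subset B$ be a subpolyhedron of dimension at most $q$.
Let $g:X\to Y$ be a map whose barycentric coordinate $g_v$ has closed support in $O_v$ for every $v$.
Then $g$ is null-homotopic.
\end{lemma}

\begin{proof}
Order the vertices of $Y$.
Let $E$ be the realisation of the semi-simplicial space of pairs $(\sigma,y)$ with $y\in O_v$ for all $v\in\sigma$.
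This is degreewise open in the product of $Y$ and $B$.
By \cite[Propositions 2.6 and 2.8]{GRW18}, the map $E\to B$ is a Serre microfibration, and it is $(q+1)$-connected because its fibres are $q$-connected.
Hence $E$ is $q$-connected.
The map $g$ factors through $E$.
\end{proof}

\begin{lemma}\label{lem:upper}
Suppose that $X$ and the links of all its simplices with at most $j$ vertices are $q$-connected.
Then the poset $X_{>j}$ of simplices with more than $j$ vertices is $q$-connected.
\end{lemma}

\begin{proof}
For $1\le a\le j$, the poset $X_{>a-1}$ is obtained from $X_{>a}$ by coning off the link of each simplex with $a$ vertices.
So the inclusion $X_{>j}\subset X_{>0}\cong X$ is $(q+1)$-connected.
\end{proof}

\begin{lemma}\label{lem:relation}
Let $\mathcal R$ be a relation between the simplices of $X$ and those of $Y$, closed under passing to faces on both sides.
Suppose that the subcomplex related to any one simplex of $X$ or of $Y$ is $q$-connected.
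Then $X$ is $q$-connected if and only if $Y$ is.
\end{lemma}

\begin{proof}
Order $\mathcal R$ by inclusion.
The subposet $\{(\sigma',\tau)\in\mathcal R\mid\sigma'\supseteq\sigma\}$ retracts onto the subcomplex related to $\sigma$, by $(\sigma',\tau)\mapsto(\sigma,\tau)$.
By Quillen's fibre lemma in the form of \cite{Bjo03}, $\mathcal R$ is $q$-connected if and only if $X$ is.
The same holds for $Y$.
\end{proof}

\section{Connectivity of the complex of summands}

In this section $(S,P,\rho)$ is a marked sphere with $m\ge s$ and $m\ge2$.

\subsection{Visible summands}

\begin{definition}
Let $\Delta_p$, $p\in P$, be disjoint closed discs around the marked points.
A smooth Riemannian metric $h$ on $S$ is \emph{admissible} for these discs if
\begin{enumerate}[(i),topsep=0pt,itemsep=0pt]
\item its area is at most $m$;
\item $|\rho(\gamma)|\le2\pi\length_h(\gamma)$ for every smooth simple closed curve $\gamma\subset S\setminus P$ that is not contained in any $\Delta_p$.
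\end{enumerate}
\end{definition}

Given $h$, we identify $S\setminus\{\infty\}$ conformally with $\mathbb C$, sending two chosen nodal points to $0$ and $1$.
This identification depends continuously on $h$ by \cite{AB60}.

An \emph{annulus} is a set $A=\{r\le|z-a|\le r'\}$ with $0\le r<r'<\infty$, so round discs are included.
For $\lambda\ge1$ we write $\lambda A=\{r/\lambda\le|z-a|\le\lambda r'\}$.
We need the following case of \cite[Theorem 1.1]{GNY04}.

\begin{theorem}[Grigor'yan--Netrusov--Yau]\label{thm:GNY}
There is a constant $0<\kappa\le1$ with the following property.
For every finite non-atomic measure $\nu$ on $\mathbb C$ and every $N\ge1$, there are annuli $A_1,\ldots,A_N$ with $\nu(A_i)\ge\kappa\nu(\mathbb C)/N$ such that the annuli $\frac74A_i$ are pairwise disjoint.
\end{theorem}

The original statement uses half-open annuli and the factor $2$, and it implies this one.
We fix absolute constants $Q$ and $\Lambda=12Q/\kappa$, with $Q$ so large that
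\begin{equation}\label{eq:Q}
Q-1\ge303\sqrt\Lambda+12 .
\end{equation}

\begin{definition}
A vertex of $K$ is \emph{visible} for $h$ if there is an annulus $A$ such that the vertex has a representative in the interior of $\frac32A$, while $\frac74A$ contains at most $\Lambda$ marked points.
Let $K_h$ be the full subcomplex on the visible vertices.
\end{definition}

For a fixed vertex, visibility is an open condition on $h$.

\begin{proposition}\label{prop:visible}
There is an absolute constant $C_1$ such that $K_h$ is $q$-connected whenever $h$ is admissible, $q\ge0$ and $m\ge C_1(q+s)$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{Disjoint annuli with many nodal points.}

Let $\eta$ be $1/100$ of the least distance between marked points in $\mathbb C$.
Let $\nu$ be the measure that spreads unit mass uniformly over the disc of radius $\eta$ about each nodal point.
We may assume $m\ge Q/\kappa$.
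Apply Theorem \ref{thm:GNY} with $N=\lfloor\kappa m/Q\rfloor\ge\kappa m/(2Q)$, and put $A_i^+=\frac74A_i$.

Each $A_i$ meets at least $Q$ of the small discs, so its outer radius is at least $49\eta$.
If its inner radius is at least $4\eta$, the centres of all these discs lie in $\frac43A_i$.
Otherwise at most one centre fails to do so.
Hence $\frac43A_i$ contains at least $Q-1$ nodal points.

\textbf{Step 2.} \emph{At least $N/2-2s$ of the $A_i^+$ contain a visible summand.}

The area of $S$ and the number of marked points add up to at most $3m$.
So for at least $N/2$ indices $i$, the area of $A_i^+$ and its number of marked points are both at most $6m/N\le\Lambda$.
Fix such an index, and let $r<r'$ be the radii of $A_i$.
For the concentric circles $\gamma_x$ of radius $x$, the Cauchy--Schwarz inequality gives
\[
\int_{4r'/3}^{3r'/2}\length_h(\gamma_x)^2\,\frac{dx}x\le2\pi\Lambda .
\]
Since $2\pi/\log(9/8)<64$, some circle $\gamma_x$ with $4r'/3<x<3r'/2$ misses $P$ and has length at most $8\sqrt\Lambda$.
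If $r>0$, the same holds for some $x$ with $2r/3<x<3r/4$.
Let $D_i$ be the closed region bounded by the chosen circle or circles.
It contains $\frac43A_i$ and lies in the interior of $\frac32A_i$.

Discard $i$ if $D_i$ contains a special point.
Discard it also if a boundary circle of $D_i$ lies in $\Delta_p$ and encloses $p$ there, for some special $p$.
For a given $p$, the second event happens at most once.
Indeed, two such circles are nested in $\Delta_p$.
The region that owns the inner one is connected and contains nodal points, so it would meet the outer one.
We have thus discarded at most $2s$ indices.

For a remaining index, each boundary circle $\gamma$ of $D_i$ satisfies $|\rho(\gamma)|\le16\pi\sqrt\Lambda$.
This is admissibility if $\gamma$ lies in no $\Delta_p$, and otherwise $|\rho(\gamma)|\le2$.
Cap off each boundary circle with a disc containing one special point.
The resulting marked sphere has $\ell\le101\sqrt\Lambda$ and at least $Q-1$ nodal points.
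By \eqref{eq:Q} and Lemma \ref{lem:exist} it has a summand, which can be isotoped off the caps into $D_i$.
This summand is visible.

\textbf{Step 3.} \emph{If $\frac74A$ contains at most $\Lambda$ marked points, then $\frac32A$ meets at most $\Lambda+3000$ of the $A_i^+$.}

At most $\Lambda$ of the $A_i^+$ are contained in $\frac74A$, because each contains a marked point.
Any other $A_i^+$ that meets $\frac32A$ crosses one of the two components of $\frac74A\setminus\frac32A$.
Such a component is bounded by concentric circles of radii $\lambda$ and $7\lambda/6$, for some $\lambda$.

An annulus $A_i^+$ meeting both circles has outer radius at least $\lambda/12$.
Its inner radius is less than a third of its outer radius, so its width is at least $\lambda/18$.
It therefore contains a round disc of radius $\lambda/36$ that meets the circle of radius $\lambda$.
These discs are disjoint and lie in a disc of radius $19\lambda/18$, so there are at most $38^2$ of them.
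Finally, $2\cdot38^2<3000$.

\textbf{Step 4.}
Choose $C_1$ so that $m\ge C_1(q+s)$ implies $N/2-2s>(2q+2)(\Lambda+3000)$.
By Steps 2 and 3, for any $2q+2$ visible summands there is a visible summand disjoint from all of them.
Lemma \ref{lem:flag} applies.
\end{proof}

\subsection{Families of admissible metrics}

Let $X\subset K$ be a finite subcomplex of dimension at most $q$.
We realise the cone $CX$ as the set of vectors $y=(y_v)$, indexed by the vertices of $X$, such that $y_v\ge0$, $\sum y_v\le1$, and the support of $y$ is empty or a simplex of $X$.
Thus $X=\{\sum y_v=1\}$.
Put $\theta=1/(4q+4)$.

\begin{proposition}\label{prop:family}
There are discs $\Delta_p$ and a continuous family of admissible metrics $h_y$, $y\in CX$, such that the vertex $v$ is visible for $h_y$ whenever $y_v\ge2\theta$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{Functions that bound the monodromy.}

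Let $V$ be the flat bundle over $S\setminus P$ with fibre $\mathbb R^2\supset\Z^2$ and monodromy $\rho$.
A smooth Euclidean metric $F$ on $V$ turns each fibre of $V/\Z^2$ into an elliptic curve.
Its period is a $\rho$-equivariant map from the universal cover of $S\setminus P$ to the upper half-plane $\mathbb H$.

Choose a smooth non-decreasing function $\chi:\mathbb R\to[0,1]$ that is $0$ on $(-\infty,1]$ and $1$ on $[1727,\infty)$.
Let $j$ be the modular function, whose orbifold values are $0$ and $1728$.
The preimage of the line $\operatorname{Re}j=864$ cuts $\mathbb H$ into pieces with dual tree $T$.
So $\chi(\operatorname{Re}j)$ lifts to an equivariant map $\mathbb H\to T$, where $T/\PSL(2,\Z)=[0,1]$.
Put $f_F=\chi(\operatorname{Re}j(F))$, a smooth function on $S\setminus P$.
For every closed curve $\gamma$ we then have
\begin{equation}\label{eq:variation}
|\rho(\gamma)|\le\int_\gamma|df_F| .
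\end{equation}
Note that $df_F=0$ wherever $F$ is parallel.

Represent each vertex $v$ of $X$ by a summand $d_v$.
Choose an outer collar $N_v$ of $d_v$, and a slightly larger annular neighbourhood $N_v'$ of $N_v$ that misses $P$.
We arrange that the discs $d_v\cup N_v'$ are disjoint for adjacent vertices.
Choose the discs $\Delta_p$ disjoint from all $N_v'$.

Pick a metric $F_0$ on $V$ such that $f_{F_0}$ has total variation less than $1+|g_p|$ along each $\partial\Delta_p$.
To get one, let the period follow the axis of $g_p$ in the tree $j^{-1}[0,1728]$, or stay at a fixed point of $g_p$, then smooth and extend.
Since $\rho(\partial d_v)=I$, there is a parallel metric $F_v$ over $N_v'$.

Let $\beta_v:S\to[0,1]$ be smooth, equal to $1$ on $N_v$ and supported in $N_v'$.
Let $\psi:[0,1]\to[0,1]$ be continuous, with $\psi(0)=0$ and $\psi=1$ on $[\theta,1]$.
Set
\[
F_y=F_0+\sum_v\psi(y_v)\,\beta_v\,(F_v-F_0),\qquad f_y=f_{F_y}.
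\]
The annuli $N_v'$ with $y_v>0$ are disjoint, so $F_y$ is positive definite.
It equals $F_0$ near the discs $\Delta_p$, and $df_y=0$ on $N_v$ whenever $y_v\ge\theta$.

\textbf{Step 2.} \emph{The metrics.}

Give $\Delta_p$ the metric of a Euclidean disc with centre $p$ and circumference $1+|g_p|$.
We choose it so that $f_{F_0}$ is $1$-Lipschitz along $\partial\Delta_p$.
The total area of these discs is $(9m+s)/4\pi<0.8\,m$.

Let $u_v$ be a smooth function on $S$ that is $0$ on $d_v$ and $1$ outside $d_v\cup N_v$.
Let $\varphi:[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,\theta]$ and to $1$ on $[2\theta,1]$.
Fix a Riemannian metric $h_*$ on $S$.
Outside the discs $\Delta_p$ use the metric
\[
df_y^2+\sum_v\varphi(y_v)\,du_v^2+\varepsilon h_* .
\]
If $\varphi(y_v)>0$, then $df_y=0$ on $N_v$ and the other terms of the sum vanish there.
So at every point the part without $\varepsilon$ has rank at most one.
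As $CX$ is compact, the area outside the discs tends to $0$ with $\varepsilon$, uniformly in $y$.

Near the circles $\partial\Delta_p$ the two metrics do not depend on $y$.
Increase them in thin neighbourhoods of these circles to obtain a smooth metric $h_y$ on $S$.
For small $\varepsilon$ and thin enough neighbourhoods, its area is at most $m$.

\textbf{Step 3.} \emph{Admissibility.}

Let $\gamma$ be a simple closed curve as in condition (ii).
We may assume that it is transverse to the circles $\partial\Delta_p$.
Let $\alpha$ be an arc of $\gamma\cap\Delta_p$, and let $r$ be the radius of $\Delta_p$.
If $\alpha$ avoids the concentric disc of radius $r/2$, radial projection moves it to $\partial\Delta_p$ and at most doubles its length.
Otherwise $\alpha$ has length at least $r$.
Being simple, it is then homotopic in $\Delta_p\setminus\{p\}$ to an arc of $\partial\Delta_p$ of length at most $2\pi r$.

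After these replacements, $\gamma$ becomes a curve along which $f_y$ has variation at most $2\pi\length_{h_y}(\gamma)$.
Now \eqref{eq:variation} gives condition (ii).

\textbf{Step 4.} \emph{Visibility.}

Suppose that $y_v\ge2\theta$.
Every arc crossing $N_v$ has length at least $1$, while the area of $N_v$ tends to $0$ with $\varepsilon$.
So the conformal modulus of $N_v$ tends to infinity, uniformly in such $y$.
A ring domain in $\mathbb C$ of large modulus contains a round annulus of large modulus that separates its boundary components.
Hence, for small $\varepsilon$, there is a round disc $A$ with $d_v\subset A$ and $\frac74A\subset d_v\cup N_v$.
The disc $\frac74A$ contains exactly $12\le\Lambda$ marked points, so $v$ is visible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $q\ge0$ and $m\ge C_1(q+s)$, with $C_1\ge2$ as in Proposition \ref{prop:visible}.
That proposition and Proposition \ref{prop:family}, applied with $X$ empty, show that $K$ is non-empty.
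It remains to show that the inclusion of any finite subcomplex $X\subset K$ of dimension at most $q$ is null-homotopic.

Take the metrics $h_y$ of Proposition \ref{prop:family}.
For each vertex $v$ of $K$, let $O_v\subset CX$ be the open set on which $v$ is visible.
The complexes $K_{h_y}$ are $q$-connected by Proposition \ref{prop:visible}.

Every $y\in X$ has a coordinate at least $4\theta$.
So we can define $g:X\to K$ by taking $g_v(y)$ proportional to $\max(y_v-2\theta,0)$.
This map is linearly homotopic to the inclusion, and $g_v$ has closed support in $O_v$.
By Lemma \ref{lem:select}, it is null-homotopic.
\end{proof}

\section{Homological stability}

\subsection{Framed summands}

Let $D$ be a disc with $n$ marked points and a base point $*\in\partial D$.
Let $\rho$ be the monodromy homomorphism given by a tuple $t$.
An embedded arc from $*$ to a marked point determines a based loop around that point, which we call a standard loop.

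\begin{definition}
A $p$-simplex of $W(t)$ is an isotopy class of systems of $12(p+1)$ arcs from $*$ to distinct nodal points, disjoint away from $*$, whose standard loops have monodromy $U^{p+1}$ when read in their order at $*$.
The face $d_i$ omits the $i$-th block of $12$ arcs.
\end{definition}

A simplex is determined by its vertices, so $W(t)$ is also a simplicial complex.
Thickening the arcs of a vertex gives a summand together with a \emph{tether}, that is, an arc from $*$ to the boundary of the summand.
Conversely, every tethered summand comes from at least one vertex.
This is the theorem of Moishezon and Livn\'e for $12$-tuples.

\begin{proposition}\label{prop:W}
There is an absolute constant $C_2$ such that $W(t)$ is $q$-connected whenever $q\ge0$ and $m\ge C_2(q+s)$.
\end{proposition}

\begin{proof}
Put $j=q+1$, and choose $C_2$ so that the hypothesis implies $m-12j\ge C_1(q+s+j)$.
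By Theorem \ref{thm:C}, the complex of summands is then $q$-connected for every marked sphere with at least $m-12j$ nodal points and size at most $s+j$.
In particular $K_{>j}$ is $q$-connected, by Lemma \ref{lem:upper}.

Let $X$ be the order complex of $K_{>j}$.
Say that a simplex $\sigma_0\subset\cdots\subset\sigma_r$ of $X$ is related to a simplex $\tau$ of $W(t)$ if
\begin{itemize}[topsep=0pt,itemsep=0pt]
\item the summands of $\tau$ belong to $\sigma_0$, and
\item the tethers of $\tau$ can be chosen to miss all the summands of $\sigma_r$, except at their end points.
\end{itemize}
This relation is closed under passing to faces.
We check the hypothesis of Lemma \ref{lem:relation}.

Fix $\sigma_0\subset\cdots\subset\sigma_r$, and collapse each summand of $\sigma_r$ to a point.
The tethers of a related $\tau$ become disjoint arcs from $*$ to distinct points coming from $\sigma_0$, avoiding all other marked points.
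By \cite[Proposition 7.2]{HW10}, the complex of such arc systems is $(|\sigma_0|-2)$-connected, where $|\sigma_0|$ is the number of vertices.
That proposition allows several base points and so applies to the links as well.
Hence the arc complex is Cohen--Macaulay of dimension $|\sigma_0|-1$.

The related subcomplex of $W(t)$ is a complete join over this arc complex.
That is, every arc has at least one lift, and arbitrary lifts of the vertices of a simplex span a simplex.
By \cite[Proposition 3.5]{HW10} it is also $(|\sigma_0|-2)$-connected, and $|\sigma_0|-2\ge q$.

Now fix $\tau$, with $a$ vertices.
The related subcomplex of $X$ is the order complex of the $\sigma\in K_{>j}$ that contain the summands of $\tau$ and whose other summands miss its tethers.
If $a>j$, this poset has a least element and is contractible.
If $a\le j$, collapse the summands and tethers of $\tau$, together with $\partial D$, to $\infty$.
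The new marked sphere has $m-12a$ nodal points and size $s$.
Our poset is $K'_{>j-a}$, where $K'$ is its complex of summands.
This is $q$-connected by Lemma \ref{lem:upper} and the choice of $C_2$.
\end{proof}

\subsection{The stabilisation map}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Write $\cH_m=\cH_m(\cO,w)$.
Let $Y_p$ be the homotopy quotient by $B_n$ of the set of pairs $(t,\tau)$, where $t$ is one of the tuples defining $\cH_m$ and $\tau$ is a $p$-simplex of $W(t)$.
This is a semi-simplicial space augmented over $Y_{-1}=\cH_m$.
The homotopy fibres of $|Y_\bullet|\to\cH_m$ are the complexes $W(t)$.

The group $B_n$ acts transitively on isotopy classes of systems of $12(p+1)$ disjoint arcs from $*$ to distinct marked points.
The stabiliser of the last $12(p+1)$ standard arcs is $B_{n-12(p+1)}$.
This system is a simplex of $W(t)$ exactly when $t=t'\bullet U^{p+1}$.
Therefore $Y_p\simeq\cH_{m-12(p+1)}$.

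Under these equivalences every face map is homotopic to the stabilisation.
Indeed, two face maps differ by a braid that permutes the last $p+1$ blocks.
Such a braid commutes with $B_{n-12(p+1)}$, and it fixes $U^{p+1}$ because each block has product $I$.
We obtain a spectral sequence with
\[
E^1_{p,i}=H_i(\cH_{m-12(p+1)}),\qquad p\ge-1,
\]
in which $d^1$ is the stabilisation for even $p$ and zero for odd $p$.
By Proposition \ref{prop:W}, it converges to zero in total degrees $p+i\le q$ if $m\ge C_2(q+s)$.

Put $C=\max(C_2,36)$.
We show by induction on $i$ that $H_i(\cH_{m-12})\to H_i(\cH_m)$ is an isomorphism for $m\ge C(i+s)$.
Its cokernel and kernel are $E^2_{-1,i}$ and $E^2_{0,i}$, and both groups vanish in the limit.
They can only be hit from groups $E^2_{p,i'}$ with $i'<i$ and $1\le p\le i-i'+1$.
For these indices $12(p+1)\le36(i-i')$, so $m-12(p+1)\ge C(i'+s)$.
By induction, one of the two differentials $d^1$ adjacent to $E^1_{p,i'}$ is an isomorphism.
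Hence $E^2_{p,i'}=0$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1}]
The isomorphism on $H_0$ is a bijection on components, so Theorem \ref{thm:A} holds one component at a time.
This gives (i).
If $w=I$, any two components have the same image after enough stabilisations, by \cite[Theorem A]{Zha23} and the theorem of Moishezon and Livn\'e.
The stabilisations are injective on components when $m\ge Cs$, which gives (ii).
\end{proof}

\section{The stable homology}

The homomorphism $B_3\to\SL(2,\Z)$ that sends $\sigma_1,\sigma_2$ to $L,R^{-1}$ has central kernel, generated by an element of exponent sum $12$.
It therefore identifies the conjugacy class $c$ of $\sigma_1$ with the set of nodal elements, compatibly with elementary transformations.
In this section we put $G=B_3$ and regard nodal tuples as elements of $c^n$.
Recall that $G$ is the group of the trefoil knot.
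The element $\sigma_1$ is a meridian, and its centraliser is the peripheral subgroup $\Z^2$.

\subsection{The rack space}

Let $M$ be the following topological monoid under juxtaposition.
An element consists of a length $r\ge0$, finitely many disjoint horizontal unit segments in $[0,r]\times(0,1)$, and a homomorphism from the fundamental group of their complement to $G$ that sends meridians to $c$.
Fundamental groups are based along the bottom edge.
Then $M$ is equivalent to the union over $n$ of the homotopy quotients of $c^n$ by $B_n$.
Its components are the spaces $K(\Gamma(t),1)$ for all nodal tuples $t$.

Let $J$ be the topological monoid generated by the group $G$ and by letters $(x,a)\in c\times[0,1]$, subject to
\[
g\,(x,a)\,g^{-1}=(gxg^{-1},a),\qquad(x,0)=1,\qquad(x,1)=x .
\]
Each element is uniquely a product $(x_1,a_1)\cdots(x_k,a_k)\,g$ with $0<a_i<1$.
So $J\to J/G$ is a covering, and $J/G$ has one $k$-cube for each element of $c^k$.
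Its faces $a_i=0$ delete $x_i$, and its faces $a_i=1$ delete $x_i$ and conjugate the later entries by it.
Thus $J/G$ is the rack space of Fenn, Rourke and Sanderson \cite{FRS07}; the monoid structure on such covers appears in \cite{Cla11}.
As $c$ generates $G$, the monoid $J$ is connected, and hence $J\simeq\Omega BJ$.

The next lemma is a form of Segal's scanning theorem \cite{Seg73}; compare \cite{RW20,Bia24}.
We include the argument because $c$ is infinite.

\begin{lemma}\label{lem:scan}
The classifying space $BM$ is homotopy equivalent to $J/G$.
\end{lemma}

\begin{proof}
Move a vertical line across an element of $M$.
At a given moment it meets some segments, listed from bottom to top, at relative positions $a_1,\ldots,a_k\in[0,1]$.
Let $x_i\in c$ be the monodromy around the $i$-th of them, measured along the line and passing to the left of the lower ones.
When the line leaves a segment at its left end, the other labels do not change.
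When it leaves at the right end, the labels above are conjugated by the label of that segment.
These are the face relations of $J/G$.
We obtain a homomorphism from $M$ to the Moore loop space of $J/G$, and so a map $BM\to J/G$.

Filter $BM$ by the total number of segments.
The $n$-th stage $F_n$ maps to the $n$-skeleton of $J/G$.
Consider the cell structure dual to the stratification of configurations by vertical alignment of their centres, which is the Salvetti complex \cite{Sal94}.
It has one cell for each ordered partition $n=n_1+\cdots+n_p$ and each label in $c^n$.
That cell is the product of the top cells for $n_1,\ldots,n_p$.
So $M$ is equivalent to a monoid built by freely attaching one $(n-1)$-cell for each element of $c^n$, $n\ge1$.

It follows that $F_n$ is obtained from $F_{n-1}$, up to homotopy, by attaching $n$-cells indexed by $c^n$.
Such a cell is dual to the configurations in which the line bisects all $n$ segments.
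It therefore meets the preimage of the centres of the $n$-cubes once, transversally, over the cube with the same label.
By induction, $F_n$ maps to the $n$-skeleton by a homotopy equivalence.
\end{proof}

\subsection{A computation with the trefoil}

\begin{lemma}\label{lem:trefoil}
The classifying space $BJ$ is homotopy equivalent to $S^3\vee S^3\vee S^4$.
\end{lemma}

\begin{proof}
\textbf{Step 1.}
Filter $BJ$ by the total number of letters $(x,a)$ with $0<a<1$.
The bottom stage is $BG$; call the next stage $Z$.
The associated graded monoid of $J$ is the semidirect product of $G$ with the free pointed monoid on $c_+\wedge S^1$.
The bar construction of a free monoid is the suspension of its space of generators, and lies in degree one.
So the graded pieces of $BJ$ in degrees at least $2$ are homotopy orbits of contractible spaces.
Hence $Z\to BJ$ is a homology equivalence.

The simplices of $Z$ outside $BG$ have exactly one entry of the form $(x,a)g$.
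The group $G\times G$ acts transitively on the pairs $(x,g)\in c\times G$ by multiplication on the two sides of this entry, with stabiliser the centraliser $\Z^2$.
Thus $Z$ is obtained from $BG$ by attaching $[0,1]^2\times B\Z^2$.
The first coordinate of the square is $a$, and the second is the simplicial coordinate along the distinguished entry.
The boundary of the square traces the loop $(x,1)(x,0)^{-1}=x$.

Take for $BG$ the exterior $E$ of the trefoil, and for $B\Z^2$ its boundary $S^1_\mu\times S^1_\lambda$, where $\mu$ is the meridian.
Since $E$ is aspherical, the attaching map is homotopic to
\[
S^1\times S^1_\mu\times S^1_\lambda\longrightarrow\partial E,\qquad(\vartheta,\mu,\lambda)\longmapsto(\vartheta+\mu,\lambda).
\]

\textbf{Step 2.}
The double mapping cylinder of the two maps $(\vartheta,\mu)\mapsto\vartheta+\mu$ and $(\vartheta,\mu)\mapsto\mu$ is the join $S^1*S^1=S^3$.
So $Z$ is the union of $E$ and $S^3\times S^1_\lambda$, where $\partial E$ is glued to $S^1_\mu\times S^1_\lambda$ and $S^1_\mu\subset S^3$ is unknotted.

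Let $\delta\subset S^3$ be a disc bounded by $S^1_\mu$.
Then $E\cup(\delta\times S^1_\lambda)$ is the meridional filling of the knot exterior, which is a $3$-sphere.
Therefore $Z$ is the union of this sphere and $S^3\times S^1_\lambda$ along $\delta\times S^1_\lambda$.
This solid torus is null-homotopic in the sphere, so
\[
Z\simeq S^3\vee\big(S^3\times S^1/\,\mathrm{pt}\times S^1\big)\simeq S^3\vee S^3\vee S^4 .
\]
Both $Z$ and $BJ$ are simply connected, the latter because $J$ is connected.
So $Z\to BJ$ is a homotopy equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The product of $U$ is central in $G$, so a copy of $U$ can be braided past any tuple without changing either of them.
Hence the class $[U]\in\pi_0M$ is central in $H_*(M)$.
By the theorem of Moishezon and Livn\'e, every conjugate of $U$ is Hurwitz equivalent to $U$.
So every $x\in c$ divides $[U]$ in $\pi_0M$, on either side after a cyclic permutation.
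Inverting $[U]$ therefore inverts all of $\pi_0M$.

The group completion theorem \cite{MS76} now gives $H_*(M)[U^{-1}]\cong H_*(\Omega BM)$.
Restricting to the component of $t$, we find
\[
\varinjlim_k H_*(\Gamma(t\bullet U^k))\cong H_*(\Omega_0BM),
\]
where $\Omega_0$ denotes the component of the constant loop.
By Lemmata \ref{lem:scan} and \ref{lem:trefoil},
\[
\Omega_0BM\simeq\Omega_0(J/G)\simeq\Omega_0J\simeq\Omega^2_0BJ\simeq\Omega^2(S^3\vee S^3\vee S^4).
\]
Apply Theorem \ref{thm:A} with $\cO$ empty, one component at a time.
In the stated range it shows that $H_i(\Gamma(t))$ maps isomorphically to the limit.
\end{proof}

We end with the proof of Corollary \ref{cor:2}.

\begin{proof}[Proof of Corollary \ref{cor:2}]
The product of $t_m$ has finite order or is conjugate to $\pm L^{\pm1}$.
So $|w|\le2$, and Theorem \ref{thm:B} applies for $m\ge C(i+9)$.
The first homology of the double loop space is $\pi_3(S^3\vee S^3\vee S^4)=\Z^2$.

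The rational homotopy of $\Omega(S^3\vee S^3\vee S^4)$ is the free graded Lie algebra on generators of degrees $2$, $2$ and $3$.
Its dimensions grow exponentially, and in degrees $2,\ldots,6$ they are $2,1,1,2,3$.
The rational homology of the double loop space is the free graded-commutative algebra on this Lie algebra, shifted down by one.
Its Poincar\'e series is
\[
\frac{(1+x)^2(1+x^3)(1+x^5)^3\cdots}{(1-x^2)(1-x^4)^2\cdots}=1+2x+2x^2+3x^3+6x^4+11x^5+\cdots.\qedhere
\]
\end{proof}

\end{document}
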